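\documentclass{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\rep}[1]{\Upsilon^{#1}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cotor}{Cotor}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
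\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Partial groups and spaces of regularity zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{partial group, fusion system, classifying space, regularity}
\subjclass[2020]{Primary: 55R35, 20D20. Secondary: 20N99, 18N50, 20J06, 13D45}

\begin{document}

\begin{abstract}
We show that a finite partial group has the same $p$-completion as a linking locality exactly when the centralizers of its $p$-subgroups have mod $p$ cohomology of Castelnuovo--Mumford regularity zero.
This converse to a theorem of Symonds follows from a characterization of the classifying spaces of saturated fusion systems among all $p$-profinite spaces, which presupposes neither a Sylow subgroup nor a fusion system.
We also obtain a uniform construction, at every prime, of the finite Chevalley forms of $p$-compact groups.
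\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

A saturated fusion system $\F$ over a finite $p$-group has a classifying space $B\F$, the $p$-completed nerve of its centric linking system \cite{BLO}.
For the fusion system of a finite group $G$ this is $BG^\wedge_p$.
Chermak proved that linking systems exist and are unique by recasting them as certain finite partial groups, the linking localities \cite{Che}.
The space $B\F$ is also the $p$-completion of the linking locality, viewed as a simplicial set \cite{Gon}; see also \cite{HLS}.

Hackney and Lynd identified partial groups with reduced spiny symmetric sets, and used this to compute their colimits \cite{HL}.
Colimits produce many finite partial groups, and these often have no Sylow subgroup.
In a locality, a Sylow subgroup and a collection of its subgroups are part of the data.
We ask instead which property of a symmetric set, or of a space, forces it to have the $p$-local structure of a finite group.

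Throughout, $H^*$ is cohomology with coefficients in $k=\mathbb{F}_p$.
The \emph{regularity} of a finitely generated graded-commutative $k$-algebra $H$ is
\[
\reg H=\max\{\,i+j \mid H^i_{\mathfrak m}(H)^j\neq 0\,\},
\]
where $H^i_{\mathfrak m}$ is local cohomology at the ideal $\mathfrak m=H^{>0}$.
Benson conjectured \cite{Ben04}, and Symonds proved \cite{Sym}, that $\reg H^*(G)=0$ for every finite group $G$.
Our first result is a converse.
For a partial group $X$ and a finite group $P$, let $X^P$ be the internal hom of symmetric sets.
Its vertices are the homomorphisms $P\to X$, and we call two of them \emph{conjugate} if they lie in the same component.
If $X$ is a group, the components are equivalent to the centralizers of these homomorphisms.

\begin{maintheorem}\label{thm A}
The following are equivalent for a finite partial group $X$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The $p$-completion of $X$ is the classifying space of a saturated fusion system.
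\item $\reg H^*(X^P)=0$ for every finite $p$-group $P$.
\end{enumerate}
In this case $X$ has a $p$-subgroup $S$ into which every homomorphism from a finite $p$-group can be conjugated, and conjugation defines a saturated fusion system over $S$.
\end{maintheorem}

This is a special case of a statement about spaces.
We work with $p$-profinite spaces, where Lannes's theory holds without side conditions.
For $f\colon BP\to X$, write $C_X(f)$ for the component of $f$ in the mapping space $X^{BP}$.
Say that $X$ \emph{contains a circle} if some map $B\Z/p^\infty\to X$ is not null on $B\Z/p$.

\begin{maintheorem}\label{thm B}
A connected $p$-profinite space $X$ is the classifying space of a saturated fusion system over a finite $p$-group if and only if
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $H^*(X)$ is a finitely generated algebra,
\item $X$ contains no circle, and
\item $\reg H^*(C_X(f))=0$ for every finite $p$-group $P$ and every $f\colon BP\to X$.
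\end{enumerate}
\end{maintheorem}

The rings whose regularity appears in these theorems are automatically finitely generated (Corollary~\ref{cor noetherian} and Proposition~\ref{prop partial}).

Earlier recognition theorems for the spaces $B\F$ start from a map $BS\to X$ that is to serve as a Sylow subgroup.
Broto, Levi, and Oliver assume that its fusion system is saturated, that it is centric on centric subgroups, and that $X$ is the completed nerve of the resulting linking system \cite[Theorem 7.5]{BLO}.
Broto and M\o ller assume the Sylow property together with conditions on centralizers \cite[\S4]{BM}.
Ragnarsson, following a proposal of Miller, assumes a stable transfer \cite{Rag}.
In Theorem~\ref{thm B}, Sylow's theorem, saturation, and the linking system are all conclusions.

We prove Theorem~\ref{thm B} with regularity replaced by a smaller invariant, the \emph{dimension}, which is additive in suitable fibrations.
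In that form the hypotheses can be easy to check.

\begin{maincorollary}\label{cor C}
Let $p$ be any prime, $G$ a connected $p$-compact group, and $\psi\colon BG\to BG$ a map which does not have $1$ as an eigenvalue on $\pi_*(BG)\otimes\Q$.
Then the homotopy equalizer of $\psi$ and the identity is the classifying space of a saturated fusion system over a finite $p$-group.
\end{maincorollary}

For $p$ odd, $G$ simply connected, and $\psi$ an unstable Adams operation twisted by an automorphism of order prime to $p$, this is the main theorem of \cite{BM}, proved there using the classification of $p$-compact groups.
For $G=DI(4)$ and an Adams operation one obtains Benson's space \cite{Ben98}, and the result is due to Levi and Oliver \cite{LO}, who constructed the fusion system explicitly.
Our proof uses no classification and treats no case separately.

The proof of Theorem~\ref{thm B} is an induction which alternates between centralizers and central quotients, in the manner of Dwyer and Wilkerson \cite{DW94}.
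Section~\ref{sec dimension} introduces dimension, and Section~\ref{sec quotients} shows that the hypotheses pass to central quotients.
In Section~\ref{sec sylow} we assemble the centralizers into a disjoint union of classifying spaces whose cohomology differs from that of $X$ in finitely many degrees.
The bound on dimension removes this difference in Section~\ref{sec main}.
Section~\ref{sec partial} treats partial groups, and ends with an example showing that elementary abelian groups $P$ do not suffice in either theorem.

\section{Profinite spaces and fusion systems}

\subsection{Profinite spaces}
A space is \emph{$p$-finite} if it has finitely many components and finitely many nontrivial homotopy groups, all finite $p$-groups.
A \emph{$p$-profinite space} is a pro-object in the $\infty$-category of $p$-finite spaces.
Mapping spaces out of $p$-finite spaces and fibers are formed levelwise, and cochains are colimits over the levels.
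We use the following facts from \cite{Lan,Mor}, \cite[\S3]{DAG}, and \cite[Appendix E]{SAG}.
The letter $P$ always denotes a finite $p$-group, and $V$ an elementary abelian one.

\begin{enumerate}[label=(P\arabic*)]
\item Completion $K\mapsto\widehat K$ preserves $H^*$ and has a right adjoint $U$. A map of $p$-profinite spaces is an equivalence if it becomes one under $H^*$ or under $U$. If $H^*K$ has finite type, then $U\widehat K$ is the Bousfield--Kan completion of $K$.
\item The functor $X\mapsto X^{BP}$ preserves finite colimits, and $U(X^{BP})=\Map(BP,UX)$.
\item $H^*(X^{BV})\cong T_VH^*X$, where $T_V$ is Lannes's functor. In particular, maps $BV\to X$ are classified by their effect on $H^*$.
\end{enumerate}
By (P1), if $UX$ is $p$-complete with cohomology of finite type, then $X$ is the completion of $UX$. We then identify the two.
Until Section~\ref{sec partial}, a \emph{space} is $p$-profinite unless we say otherwise.

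Call $X$ \emph{noetherian} if $H^*X$ is a finitely generated algebra.
For $\phi\colon BV\to X$, let $\fp_\phi\subset H^*X$ be the ideal of classes which become nilpotent in $H^*BV$.
The following hold for noetherian $X$.
\begin{enumerate}[label=(N\arabic*)]
\item $X^{BV}$ is noetherian, so $[BV,X]$ is finite. If $X$ is connected, the inclusion of constant maps is an equivalence from $X$ to the null component \cite{DW90,Henn}.
\item If an ideal of $H^*X$ is closed under the Steenrod operations, then each prime minimal over it has the form $\fp_\phi$ \cite{Rec,BZ}.
\end{enumerate}

\subsection{Subgroups}
A map is \emph{essential} if it is not null.
We call $f\colon BP\to X$ a \emph{monomorphism}, and $(P,f)$ a \emph{subgroup} of $X$, if $f$ is essential on each subgroup of order $p$.
We then also write $C_X(P)$ for $C_X(f)$.
The lemmas in this subsection are adaptations of known arguments \cite{DW94,Henn}.

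\begin{lemma}\label{lem kernel}
Let $X$ be connected and noetherian, and let $f\colon BP\to X$.
The elements $x$ such that $f$ is null on $B\langle x\rangle$ form a normal subgroup $\ker f$.
If $K\leq\ker f$ is normal in $P$, then $f$ factors through a map $\bar f\colon B(P/K)\to X$, unique up to homotopy, and $C_X(\bar f)\simeq C_X(f)$.
For $K=\ker f$ the map $\bar f$ is a monomorphism.
\end{lemma}
\begin{proof}
Let $Z\leq P$ be central of order $p$.
Then $X^{BP}$ is the space of sections of a bundle over $B(P/Z)$ with fiber $X^{BZ}$.
By (N1), $X^{B(P/Z)}\to X^{BP}$ is an equivalence onto the components of maps which are null on $BZ$.

All assertions now follow by induction on $|P|$, provided that a map $f$ which is not a monomorphism is null on some such $Z$.
This is clear if $|P|=p$.
Otherwise, the restriction of $f$ to some maximal subgroup of $P$ has nontrivial kernel.
That kernel is normal in $P$, so it meets the center.
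\end{proof}

We note two consequences.
First, if $Z\leq Z(P)$, then multiplication $Z\times P\to P$ gives a lift $f'\colon BP\to C=C_X(f|_{BZ})$ of $f$, and
\begin{equation}\label{eq iterated}
C_C(f')\simeq C_X(f).
\end{equation}
Second, evaluation $C_X(f)\to X$ preserves monomorphisms, since a map $B(\Z/p\times P)\to X$ which is null on the first factor comes from the second.

\begin{lemma}\label{lem finite}
Let $Y$ be noetherian, and suppose that $g\colon Y\to D$ takes essential maps from $B\Z/p$ to essential maps.
Then $H^*Y$ is a finitely generated module over finitely many classes from $H^*D$.
\end{lemma}
\begin{proof}
Let $\fp_\phi$ be minimal over the ideal generated by $g^*H^{>0}D$, with $\phi\colon BV\to Y$ a monomorphism.
Let $e$ be the restriction of $\phi$ to a subgroup of order $p$.
Then $e^*g^*H^{>0}D$ consists of nilpotent classes and is closed under the Bockstein, so it is zero.
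Thus $ge$ is null by (P3), contrary to hypothesis.
Hence $V=1$, and the ideal has finite codimension.
\end{proof}

\begin{lemma}\label{lem bounded}
A connected noetherian space $X$ contains no circle if and only if the orders of its subgroups are bounded.
\end{lemma}
\begin{proof}
A circle gives subgroups of every order $p^n$.
Suppose there is no circle.
The monomorphisms form a closed subset of the profinite set $[B\Z/p^n,X]$.
If these subsets were all nonempty, their inverse limit would be nonempty and would give a circle.
So the exponents of subgroups are bounded.
By Lemma~\ref{lem finite}, the ranks of elementary abelian subgroups are at most the Krull dimension of $H^*X$.
Thus abelian subgroups have bounded order.
Finally, every finite $p$-group has a self-centralizing abelian normal subgroup.
\end{proof}

\begin{lemma}\label{lem cofinite}
Let $g\colon Y\to X$ be a map of noetherian spaces, with $X$ connected.
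Suppose $g$ induces an equivalence from the union of the essential components of $Y^{B\Z/p}$ to that of $X^{B\Z/p}$.
Then $H^*(X,Y)$ is finite-dimensional.
\end{lemma}
\begin{proof}
Put $H=H^*X$, $\Lambda=H^*B\Z/p$, and $T=T_{\Z/p}$.
Let $N$ be the kernel or the cokernel of $g^*$.
It is an unstable $H$-module, finitely generated by Lemma~\ref{lem finite}.
Since $T$ is exact, the summand $(TN)_z$ of $TN$ is zero for each essential $z\colon B\Z/p\to X$.

Suppose $N$ is infinite.
Its annihilator is closed under the Steenrod operations, so by (N2) it lies in $\fp_z$ for some essential $z$.
Then $N'=N\otimes_H\Lambda$, formed using $z^*$, is nonzero after inverting the generator of $\Lambda^2$.
The localization theorem of \cite{DW91} says that this localization is extended from $\operatorname{Fix}N'=(TN')_{\mathrm{id}}\otimes_\Lambda k$, so $(TN')_{\mathrm{id}}\neq0$.
But $T$ preserves tensor products, so $(TN')_{\mathrm{id}}=(TN)_z\otimes_{(TH)_z}\Lambda=0$.
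\end{proof}

\subsection{Fusion systems}
For a subgroup $(S,f)$ of $X$, let $\F_S(X)$ be the fusion system over $S$ whose morphisms $P\to Q$ are the injections $\varphi$ with $f\circ B\varphi\simeq f|_{BP}$.
We call $X$ a \emph{$p$-local finite group} if $X\simeq B\F$ for a saturated fusion system $\F$ over a finite $p$-group $S$.
The canonical monomorphism $BS\to X$ is then called a \emph{Sylow subgroup}.
Here is what we need about these.

\begin{enumerate}[label=(F\arabic*)]
\item Every map $BP\to B\F$ factors through $BS$, and $\F_S(B\F)=\F$. If $P\leq S$ is fully centralized, then $C_{B\F}(P)\simeq BC_\F(P)$, with Sylow subgroup $C_S(P)$. If $P$ is $\F$-centric, then $BZ(P)\to C_{B\F}(P)$ is an equivalence \cite[\S4, Theorem 6.3]{BLO}.
\item $H^*B\F$ is noetherian and restricts isomorphically to the $\F$-stable elements of $H^*BS$ \cite[Theorem 5.8]{BLO}. Its regularity is zero \cite{Sym,KL}.
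\item Let $\F$ be saturated. Any lift of $P\mapsto BP$ to a diagram of ordinary spaces on the centric orbit category $\mathcal O(\F^c)$ has as its homotopy colimit the nerve of a centric linking system for $\F$ \cite[\S2]{BLO}.
\item If $Z$ is a finite abelian $p$-group, the total space of a principal $BZ$-bundle over a $p$-local finite group is a $p$-local finite group \cite[Theorem E]{BCGLO}.
\item A fusion system $\F$ over $S$ is saturated if there is a set $\mathfrak X$ of elements of order $p$ with the following properties \cite[Proposition 1.1]{LO}.
\begin{enumerate}[label=(\roman*)]
\item Each element of order $p$ is $\F$-conjugate to a member of $\mathfrak X$.
\item If $x$ is $\F$-conjugate to $y\in\mathfrak X$, some morphism $C_S(x)\to C_S(y)$ of $\F$ sends $x$ to $y$.
\item $C_\F(y)$ is saturated over $C_S(y)$ for each $y\in\mathfrak X$.
\end{enumerate}
\end{enumerate}

\section{The dimension of a noetherian space}\label{sec dimension}

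We use Koszul objects, as in the work on duality in \cite{BC,DGI}.
Let $R=C^*X$ be the $E_\infty$-algebra of cochains, graded cohomologically.
For an $R$-module $M$ and a class $\eta\in H^*X$ of positive even degree, let $M/\eta$ be the cofiber of $\eta\colon M[-|\eta|]\to M$.
For a sequence $\zeta=(\zeta_1,\dots,\zeta_r)$ of such classes, put
\[
M/\zeta=M\otimes_R R/\zeta_1\otimes_R\dots\otimes_R R/\zeta_r,
\qquad
\sigma(\zeta)=\sum_i(|\zeta_i|-1).
\]
Each $\zeta_i$ acts nilpotently on $H^*(M/\zeta)$.
The connecting maps give a natural homomorphism
\[
\pi\colon H^{d+\sigma(\zeta)}(M/\zeta)\to H^d(M),
\]
whose image is annihilated by every $\zeta_i$.

Call $M$ \emph{finite} if $H^*M$ is finite-dimensional, and let $\tp M$ be the largest degree in which $H^*M$ is nonzero.
The long exact sequences, taken one class at a time, give two facts.
\begin{enumerate}[label=(K\arabic*)]
\item If $M$ is finite and $d=\tp M$, then $M/\zeta$ is finite, $\tp(M/\zeta)=d+\sigma(\zeta)$, and $\pi$ is an isomorphism in that degree.
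\item Suppose $H^*M$ is bounded below, and $H^*(M/\zeta)$ is finitely generated over $k[a]$ for another, possibly empty, sequence $a$. Then $H^*M$ is finitely generated over $k[a,\zeta]$.
\end{enumerate}
For (K2), use the injection $H^*M/\eta H^*M\to H^*(M/\eta)$ and the graded Nakayama lemma.

\begin{definition}
Let $X$ be nonempty and noetherian.
A \emph{parameter sequence} is a sequence $\zeta$ as above such that $H^*X$ is finitely generated over the polynomial ring $k[\zeta]$.
The \emph{dimension} of $X$ is
\[
\dim X=\tp(C^*X/\zeta)-\sigma(\zeta).
\]
\end{definition}

Concatenating two parameter sequences and applying (K1) shows that this is independent of $\zeta$.
If $C^*X$ is finite, then $\dim X=\tp C^*X$.
One computes directly that $\dim B\Z/p=0$ and $\dim BS^1=-1$.

\begin{lemma}\label{lem reg}
We have $\dim X\leq\reg H^*X$.
\end{lemma}
\begin{proof}
Filtering by the cells of the Koszul object gives a spectral sequence
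\[
\Tor_i^{k[\zeta]}(k,H^*X)^j\Longrightarrow H^{j-i}(C^*X/\zeta).
\]
The left side vanishes for $j-i>\reg H^*X+\sigma(\zeta)$, by the description of regularity in terms of minimal resolutions \cite[\S1]{Sym}.
\end{proof}

\begin{lemma}\label{lem additive}
Let $F\to Y\to D$ be a fibration with $D$ connected and noetherian.
Suppose that $F$ is nonempty and noetherian, and that a sequence $\xi$ in $H^*Y$ restricts to a parameter sequence for $F$.
Then $Y$ is noetherian and $\dim Y=\dim D+\dim F$.
\end{lemma}
\begin{proof}
Put $R=C^*D$ and $d=\tp(C^*F/\xi)$.
The $R$-module $C^*Y/\xi$ consists of the sections of a local system with fiber $C^*F/\xi$.
Fiberwise truncation filters it with quotients $C^*(D;H^j(C^*F/\xi))[-j]$.
The pro-$p$ group $\pi_1D$ acts unipotently on these finite coefficient groups.
So $C^*Y/\xi$ has a finite filtration with quotients $R[-j]$, $j\leq d$, of which the last is $R[-d]$.

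Let $\zeta$ be a parameter sequence for $D$ and $t=\tp(R/\zeta)$.
Then $C^*Y/(\xi,\zeta)$ is finite, and it maps to $(R/\zeta)[-d]$ with fiber concentrated in degrees at most $d+t$.
Hence its top degree is $d+t$.
By (K2), $(\xi,\zeta)$ is a parameter sequence for $Y$.
\end{proof}

In particular, the lemma applies with $\xi$ empty whenever $C^*F$ is finite.
The next result is where dimension zero will be used.

\begin{proposition}\label{prop rigid}
Let $g\colon Y\to X$ be a map of nonempty noetherian spaces of dimension at most zero, with $X$ connected.
Suppose that $H^*(X,Y)$ is finite-dimensional, and that each component of $Y$ has infinite-dimensional cohomology.
Then $g$ is an equivalence.
\end{proposition}
\begin{proof}
Let $M=C^*(X,Y)$, and suppose $M\neq0$.
Since $H^0M=0$, we have $d=\tp M\geq1$.
A parameter sequence $\zeta$ for $X$ is also one for $Y$.
Put $\sigma=\sigma(\zeta)$ and consider the exact sequence
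\[
H^{d-1+\sigma}(C^*Y/\zeta)\xrightarrow{\ \delta\ }H^{d+\sigma}(M/\zeta)\longrightarrow H^{d+\sigma}(C^*X/\zeta).
\]
The last group is zero since $\dim X\leq0$, and $\pi$ identifies the middle one with $H^dM\neq0$.
Thus $\delta\neq0$, and $\dim Y\leq0$ forces $d=1$.

By naturality, $\pi\delta$ factors through $\pi\colon H^\sigma(C^*Y/\zeta)\to H^0Y$.
The image of this map is annihilated by all $\zeta_i$.
On each component of $Y$ some $\zeta_i$ is nonzero, so the image is zero.
Hence $\delta=0$, a contradiction.
\end{proof}

\section{Central quotients}\label{sec quotients}

Our induction divides a centralizer by a central subgroup of order $p$.
The main point of this section is that doing so preserves finite generation.

\begin{lemma}\label{lem cover}
Let $Y\to D$ be a principal $Q$-bundle of connected spaces, where $Q$ is a finite $p$-group.
Then $Y$ is noetherian if and only if $D$ is, and in that case $\dim Y=\dim D$.
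\end{lemma}
\begin{proof}
If $D$ is noetherian, apply Lemma~\ref{lem additive}.
If $Y$ is noetherian, Lemma~\ref{lem finite} gives a parameter sequence $\zeta$ for $Y$ coming from $D$.
The term $E_2=H^*(Q;H^*Y)$ of the spectral sequence converging to $H^*D$ is finitely generated over $H^*(Q)[\zeta]$, as one sees by filtering $H^*Y$ by powers of the augmentation ideal of $kQ$.
This noetherian ring acts through permanent cycles, so $D$ is noetherian.
\end{proof}

\begin{proposition}\label{prop central}
Let $Z$ have order $p$, and let $C\to D$ be a principal $BZ$-bundle of connected spaces whose fiber inclusion $z\colon BZ\to C$ is essential.
Then $C$ is noetherian if and only if $D$ is, and in that case $\dim C=\dim D$.
\end{proposition}
\begin{proof}
By (P3), some class $\xi\in H^*C$ of positive even degree has $z^*\xi\neq0$.
If $D$ is noetherian, the result follows from Lemma~\ref{lem additive}.
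So suppose that $H=H^*C$ is noetherian.
Put $\Lambda=H^*BZ$ and $J=\ker(z^*\colon H\to\Lambda)$, and let $I\subset H$ be the ideal generated by the image of $H^{>0}D$.

We first show that $J\subseteq\sqrt I$.
Let $\fp_\phi$ be minimal over $I$, where $\phi\colon BV\to C$.
As in Lemma~\ref{lem finite}, for each $v\in V$ the restriction of $\phi$ to $B\langle v\rangle$ becomes null in $D$, so it factors through $z$.
Therefore the map $B(V\times Z)\to C$ given by the action has an element $(v,w)$ in its kernel.
It follows that $Z$ maps isomorphically to the quotient of $V\times Z$ by this kernel.
By Lemma~\ref{lem kernel}, $\phi$ factors through $z$, and so $J\subseteq\fp_\phi$.

Choose a finite sequence $\zeta$ in $H^*D$ generating $I$ up to radical, and put $N=H^*(C^*C/\zeta)$.
This is a finitely generated $H$-module annihilated by a power of $J$.
The action $C\times BZ\to C$ is a map over $D$, so $H$ and $N$ are $\Lambda$-comodules, compatibly with the products.
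The ideal $J$ is a subcomodule.
Let $x$ generate $\Lambda^2$.
The subalgebra $H/J\subseteq\Lambda$ is a subcomodule containing a power of $x$, so it contains $B=k[x^{p^s}]$ for some $s$.

Each $J^iN/J^{i+1}N$ is now a finitely generated $B$-module with a compatible coaction.
A nonzero element of least degree in such a module is primitive.
It generates a copy of $B$, because its annihilator is a subcomodule of $B$ and every nonzero subcomodule contains $1$.
Passing to the quotient and repeating, we find that $N$ has a finite filtration by subcomodules whose quotients are shifts of $B$.

The bar construction for $D=C_{hBZ}$ gives a convergent spectral sequence
\[
E_2=\Cotor_\Lambda(N,k)\Longrightarrow H^*(C^*D/\zeta).
\]
It is a module over the spectral sequence $\Cotor_\Lambda(k,k)\Rightarrow H^*K(Z,2)$, which collapses by the Cartan--Serre computation of the target.
The algebra dual to $\Lambda$ is
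\[
k[e]/(e^2)\otimes\bigotimes_{i\geq0}k[\gamma_i]/(\gamma_i^p),
\]
with $|e|=1$ and $\gamma_i$ dual to $x^{p^i}$.
Let $A$ be the tensor factor generated by $e,\gamma_0,\dots,\gamma_{s-1}$.
Then $\Ext_A(k,k)$ is a finitely generated tensor factor of $\Cotor_\Lambda(k,k)$, and by change of rings it maps isomorphically to $\Cotor_\Lambda(B,k)$.
Hence $E_2$ is finitely generated over this noetherian ring of permanent cycles.
It follows that $H^*(C^*D/\zeta)$ is finitely generated over finitely many classes from $H^*K(Z,2)$.
By (K2), $D$ is noetherian.
\end{proof}

Now let $X$ be connected and noetherian, let $|Z|=p$, and let $z\colon BZ\to X$ be essential.
Translation gives an action of $BZ$ on $C=C_X(z)$.
Put $\bar C=C_{hBZ}$, formed levelwise.
The fiber inclusion $BZ\to C$ is a lift of $z$, so $C$ and $\bar C$ are noetherian by (N1) and Proposition~\ref{prop central}.

\begin{proposition}\label{prop quotient}
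Let $\bar f\colon B\bar P\to\bar C$ be a map, with $\bar P$ a finite $p$-group.
Its pullback along $C\to\bar C$ is a map $f'\colon BP\to C$, where $P$ is a central extension of $\bar P$ by $Z$.
Let $f\colon BP\to X$ be the composite of $f'$ with evaluation.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\bar f$ is a monomorphism, then so is $f$.
\item $C_{\bar C}(\bar f)$ is noetherian if and only if $C_X(f)$ is, and then their dimensions agree.
\end{enumerate}
\end{proposition}
\begin{proof}
In (a), $f'$ is essential on $Z$.
Any other subgroup of order $p$ embeds in $\bar P$, so $f'$ is essential on it as well.
Evaluation preserves monomorphisms.

For (b), the adjoint $B(Z\times P)\to X$ of $f'$ is null on the antidiagonal of $Z\times Z$.
So $C_C(f')\simeq C_X(f)$ by Lemma~\ref{lem kernel}.
The same lemma identifies $C_{\bar C}(\bar f)$ with a component of $\bar C^{BP}$.
In the fibration
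\[
C^{BP}\to\bar C^{BP}\to K(Z,2)^{BP},
\]
that component maps to the null component $K(Z,2)\times B\Hom(P,Z)$ of the base.
Thus $C_{\bar C}(\bar f)$ has a connected regular cover $D$, with group contained in $\Hom(P,Z)$, which fits in a fibration $C_C(f')\to D\to K(Z,2)$.
The map $BZ\to C_C(f')$ is a lift of $z$, hence essential.
Now apply Lemma~\ref{lem cover} and Proposition~\ref{prop central}.
\end{proof}

\begin{corollary}\label{cor noetherian}
If $X$ is connected and noetherian, then so is $C_X(f)$ for every $f\colon BP\to X$.
\end{corollary}
\begin{proof}
We use induction on $|P|$, for all $X$ at once.
By Lemma~\ref{lem kernel} we may assume that $f$ is a monomorphism and $P\neq1$.
Choose $Z\leq Z(P)$ of order $p$.
The map $BP\simeq C_{BP}(Z)\to C_X(Z)=C$ is $BZ$-equivariant, so it is the pullback of a map $\bar f\colon B(P/Z)\to\bar C$.
By induction $C_{\bar C}(\bar f)$ is noetherian, and Proposition~\ref{prop quotient} applies.
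\end{proof}

\section{Sylow subgroups and saturation}\label{sec sylow}

In this section we assume that
\begin{equation}\label{eq hypothesis}
\parbox{0.8\textwidth}{$X$ is connected and noetherian, contains no circle, and $C_X(z)$ is a $p$-local finite group for every essential $z\colon B\Z/p\to X$.}
\end{equation}
By \eqref{eq iterated} and (F1), the centralizer of every nontrivial subgroup of $X$ is then a $p$-local finite group.

For subgroups $P$ and $Q$ of $X$, write $P\lesssim Q$ if $BP\to X$ factors up to homotopy through $BQ\to X$. The homomorphism $P\to Q$ is then injective.
Call $P$ and $Q$ \emph{equivalent} if moreover $|P|=|Q|$.
By Lemma~\ref{lem bounded}, every subgroup lies below one which is maximal for $\lesssim$.

Let $(S,f)$ be a subgroup and let $x\in S$ have order $p$.
We regard $x$ as a map $B\Z/p\to X$.
The homomorphism
\[
\Z/p\times C_S(x)\to S,\qquad (i,s)\mapsto x^is,
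\]
gives a monomorphism $f_x\colon BC_S(x)\to C_X(x)$.

\begin{lemma}\label{lem centric}
Let $(S,f)$ be a nontrivial subgroup of $X$ and put $\F=\F_S(X)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The fusion system of $f_x$ is $C_\F(x)$.
\item If $S$ is maximal and $P\leq S$ is $\F$-centric, then $BZ(P)\to C_X(P)$ is an equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
An injection $\varphi$ between subgroups of $C_S(x)$ lies in the fusion system of $f_x$ exactly when $(i,s)\mapsto x^is$ and $(i,s)\mapsto x^i\varphi(s)$ induce homotopic maps to $X$.
By Lemma~\ref{lem kernel}, this means that they have the same kernel and that the resulting isomorphism between their images is in $\F$.
This proves (a).

For (b), choose $x\in Z(S)$ of order $p$. Then $x\in Z(P)$.
The map $f_x$ factors through a Sylow subgroup of $C_X(x)$, which is also a subgroup of $X$.
By maximality, $f_x$ is itself a Sylow subgroup.
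Since $P$ is centric in $C_\F(x)$, the claim follows from (a), (F1), and \eqref{eq iterated}.
\end{proof}

\begin{proposition}\label{prop sylow}
Let $S$ and $S'$ be maximal subgroups of $X$.
If there is a subgroup $R\neq1$ with $R\lesssim S$ and $R\lesssim S'$, then $S$ and $S'$ are equivalent.
\end{proposition}
\begin{proof}
Take a counterexample with $|R|$ as large as possible, and view $R$ as a subgroup of both $S$ and $S'$. It is proper in both.
It suffices to find $R_1\leq S$ and $R_1'\leq S'$, both larger than $R$, whose maps to $X$ factor through a common map $BQ\to X$ with $Q$ a finite $p$-group.
Indeed, after dividing $Q$ by the kernel we may choose a maximal subgroup $S''\gtrsim Q$.
By the choice of $R$, it is equivalent to both $S$ and $S'$.

Suppose first that $BZ(R)\to C_X(R)$ is not an equivalence.
By Lemma~\ref{lem centric}(b), $R$ is centric in neither $\F_S(X)$ nor $\F_{S'}(X)$.
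After changing the two embeddings, we may assume that $R_1=RC_S(R)$ and $R_1'=RC_{S'}(R)$ are larger than $R$.
The maps from $BC_S(R)$ and $BC_{S'}(R)$ to $C_X(R)$ both factor through a Sylow subgroup $T$ of $C_X(R)$.
Passing to adjoints and dividing by kernels, we see that the quotient $Q$ of $R\times T$ by the kernel of $B(R\times T)\to X$ is as required.

Now suppose that $BZ(R)\to C_X(R)$ is an equivalence, and work in ordinary spaces.
The space $\Aut(BR)$ of self-equivalences has identity component $BZ(R)$ and group of components $\Out(R)$.
Let $W$ be the component of the given map in
\[
\Map(BR,UX)_{h\Aut(BR)}.
\]
It classifies $BR$-fibrations equipped with a map from the total space to $UX$ which on each fiber is equivalent to the given one.
By our assumption, $W\simeq B\Gamma$, where $\Gamma\leq\Out(R)$ is the stabilizer of the given homotopy class.
The universal total space is therefore $BG$ for a finite group $G$.

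Put $R_1=N_S(R)$ and $R_1'=N_{S'}(R)$.
Then $BR_1\to B(R_1/R)$ is a fibration of the kind just described, so $BR_1\to UX$ factors through $BG$. The same holds for $R_1'$.
By Sylow's theorem in $G$, we may take $Q$ to be a Sylow $p$-subgroup of $G$.
\end{proof}

The criterion (F5) is used below as it is in \cite[\S4]{BM}.

\begin{proposition}\label{prop approximation}
There are finitely many saturated fusion systems $\F_j$ over nontrivial $p$-groups and a map
\[
g\colon Y=\coprod_j B\F_j\to X
\]
which induces an equivalence between the unions of the essential components of $Y^{B\Z/p}$ and $X^{B\Z/p}$.
\end{proposition}
\begin{proof}
Fix a nontrivial maximal subgroup $(S,f)$ and put $\F=\F_S(X)$.
Let $\mathfrak X$ be the set of $y\in S$ of order $p$ for which $f_y$ is a Sylow subgroup of $C_X(y)$.
We verify (F5).

Let $x\in S$ have order $p$, and let $T$ be a Sylow subgroup of $C_X(x)$.
Dividing the adjoint $B(\Z/p\times T)\to X$ by its kernel gives a subgroup $Q\gtrsim\langle x\rangle$.
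By Proposition~\ref{prop sylow}, $Q\lesssim S$.
So the adjoint is induced by a homomorphism $\Z/p\times T\to S$.
Let $y$ be the image of $1\in\Z/p$.
Then $y$ is $\F$-conjugate to $x$, and the Sylow subgroup $T$ factors through $f_y$.
Hence $y\in\mathfrak X$, which proves (i).

If $x$ is $\F$-conjugate to $y\in\mathfrak X$, then $f_x\simeq f_y\circ B\varphi$ for some $\varphi\colon C_S(x)\to C_S(y)$.
Evaluation shows that $\varphi$ is in $\F$, and comparing the kernels of the adjoints shows that $\varphi(x)=y$.
This proves (ii), and (iii) follows from Lemma~\ref{lem centric}(a).
Thus $\F$ is saturated.

Consider the spaces $BP$, for $\F$-centric $P\leq S$, as ordinary spaces over $UX$.
The space of maps $BP\to BQ$ over $UX$ is the fiber of $\Map(BP,BQ)\to\Map(BP,UX)$ over $f|_{BP}$.
The components which contribute are indexed by the $Q$-conjugacy classes in $\Hom_\F(P,Q)$.
Each is a copy of $BZ(P)$, and maps to $C_X(P)$ by an equivalence by Lemma~\ref{lem centric}(b).
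So these objects span a full subcategory equivalent to $\mathcal O(\F^c)$.
By (F3), its homotopy colimit gives a map $B\F\to X$ extending $f$.

The essential classes in $[B\Z/p,B\F]$ are the $\F$-conjugacy classes of elements of order $p$. They inject into the essential classes in $[B\Z/p,X]$.
Each $y\in\mathfrak X$ is fully centralized by (ii).
The map $C_{B\F}(y)\to C_X(y)$ therefore goes between two $p$-local finite groups with Sylow subgroup $C_S(y)$ and fusion system $C_\F(y)$, and it commutes with the maps from $BC_S(y)$.
It is an equivalence by (F2).

Finally, choose one $S_j$ in each equivalence class of nontrivial maximal subgroups, and put $\F_j=\F_{S_j}(X)$.
By Proposition~\ref{prop sylow}, each essential map $B\Z/p\to X$ factors through exactly one $BS_j$.
There are finitely many $j$ by (N1).
\end{proof}

\section{Classifying spaces as spaces of dimension zero}\label{sec main}

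The following statement contains Theorem~\ref{thm B}, since $B\F$ is noetherian and its subgroups have bounded order.

\begin{theorem}\label{thm main}
Let $X$ be a connected noetherian space which contains no circle.
The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $X$ is a $p$-local finite group.
\item $\reg H^*C_X(f)=0$ for every $f\colon BP\to X$.
\item $\dim C_X(f)\leq0$ for every $f\colon BP\to X$.
\end{enumerate}
\end{theorem}
\begin{proof}
By (F1) and (F2), (a) implies (b). By Lemma~\ref{lem reg}, (b) implies (c).
Assume (c).
We prove (a) by induction on the largest order $m$ of a subgroup of $X$, which exists by Lemma~\ref{lem bounded}.

If $m=1$, then $C^*X$ is finite by Lemma~\ref{lem finite} applied to $X\to\ast$.
Since $\dim X\leq0$, the space $X$ is contractible, and (a) holds.

Suppose $m>1$.
Let $z\colon B\Z/p\to X$ be essential, and form $C=C_X(z)$ and $\bar C$ as in Section~\ref{sec quotients}.
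By Proposition~\ref{prop quotient}, the noetherian space $\bar C$ satisfies (c), and its subgroups have order at most $m/p$.
So $\bar C$ is a $p$-local finite group by induction, and $C$ is one by (F4).

Thus \eqref{eq hypothesis} holds.
Let $g\colon Y\to X$ be the map of Proposition~\ref{prop approximation}; here $Y$ is nonempty because $m>1$.
By Lemma~\ref{lem cofinite}, $H^*(X,Y)$ is finite-dimensional.
Each component of $Y$ has dimension at most zero, because (a) implies (c).
Each has infinite-dimensional cohomology, because it receives an essential map from $B\Z/p$.
By Proposition~\ref{prop rigid}, $g$ is an equivalence.
In particular $Y$ has a single component.
\end{proof}

\begin{example}
Circles must be excluded.
Let $X$ be the completion of $S^1\times BS^1$.
Every $C_X(f)$ is equivalent to $X$, and $\reg H^*X=0$.
But $X$ has subgroups of unbounded order.
\end{example}

\begin{proof}[Proof of Corollary~\ref{cor C}]
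We use the following results of \cite{DW94}.
The space $BG$ is noetherian, and each component $D$ of $BG^{BP}$ is the classifying space of a $p$-compact group, so $C^*\Omega D$ is finite.
Every map $B\Z/p^\infty\to BG$ factors through a maximal torus $T$.
Finally, $H^*(BG;\Z_p)\otimes\Q$ is polynomial, and it is the ring of Weyl group invariants in $H^*(BT;\Z_p)\otimes\Q$.

Let $X$ be the homotopy equalizer.
The fibration $G\to X\to BG$ shows that $X$ is connected.
By Lemma~\ref{lem additive} and its proof, $H^*X$ is a finitely generated module over $H^*BG$.

Let $f\colon BP\to X$, and let $D$ be the component of its image in $BG^{BP}$.
The space $X^{BP}$ is the homotopy equalizer of $\psi_*$ and the identity on $BG^{BP}$.
Hence the part $Y$ of $X^{BP}$ lying over $D$ fits in a fibration $\Omega D\to Y\to D$.
Applying Lemma~\ref{lem additive} to this and to $\Omega D\to\ast\to D$ gives
\[
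\dim C_X(f)\leq\dim Y=\dim D+\dim\Omega D=0.
\]

Suppose $X$ contains a circle.
Since $H^*X$ is finite over $H^*BG$, the circle projects to an essential map $\lambda\colon B\Z/p^\infty\to BG$, and $\psi\lambda\simeq\lambda$.
Factoring $\lambda$ through $BT$ shows that $\lambda^*$ is nonzero on $H^i(BG;\Z_p)\otimes\Q$ for some $i>0$.
For the least such $i$, it gives a nonzero $\psi$-invariant functional on the indecomposables.
These are dual to $\pi_i(BG)\otimes\Q$, so $\psi$ has $1$ as an eigenvalue, contrary to hypothesis.
Theorem~\ref{thm main} now applies.
\end{proof}

\section{Finite partial groups}\label{sec partial}

We use the terminology of \cite{HL}.
A symmetric set is a presheaf on the category of nonempty finite sets, and $\rep{n}$ is the presheaf represented by $[n]=\{0,\dots,n\}$.
A \emph{partial groupoid} is a spiny symmetric set, meaning that each simplex is determined by its consecutive edges.
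It is a \emph{partial group} if it has one vertex, and it is \emph{finite} if it has finitely many edges.
We identify groupoids with their nerves, and write $\widehat X$ for the completion of the underlying simplicial set of $X$.

Let $X$ be a finite partial groupoid.
In a nondegenerate $n$-simplex $x$, the edges $x_{ij}$ with $i$ fixed are distinct (see \cite{HM} and \cite[Lemma 2.13]{HL2}).
So there are only finitely many nondegenerate simplices.
Moreover, the stabilizer $H\leq\Sigma_{n+1}$ of $x$ acts freely on $[n]$: if $h\in H$ fixes $i$, then $x_{i,h(j)}=x_{ij}$ for all $j$, so $h=1$.
The skeletal filtration therefore builds $X$ by finitely many pushouts
\begin{equation}\label{eq cell}
X''=X'\cup_A\mathcal G,\qquad A=\partial\rep{n}/H\ \subset\ \mathcal G=\rep{n}/H.
\end{equation}
Here $\mathcal G$ is a connected finite groupoid with vertex group $H$, and $A$ is an $(n-1)$-skeletal finite partial groupoid.
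The map $\mathcal G\to X''$ sends nonidentity edges to nonidentity edges.

\begin{proposition}\label{prop partial}
Let $X$ be a finite partial groupoid.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The natural map $\widehat{X^P}\to\widehat X^{BP}$ is an equivalence for every finite $p$-group $P$.
\item $H^*X$ is a finitely generated algebra, and so is each $H^*(X^P)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Both parts are proved by induction on the top skeletal degree and then on the number of pushouts \eqref{eq cell}.
The method is the usual one for finite homotopy colimits of classifying spaces; compare \cite{Qui,BK}.

(a) The symmetric set $P\times\rep{m}$ is the quotient by $P$ of the presheaf represented by the set $P\times[m]$.
So $(X^P)_m$ is the set of $P$-fixed points in $X(P\times[m])$.
It follows that $X\mapsto X^P$ preserves monomorphisms and pushouts along them.
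Such pushouts are homotopy pushouts.
By (P2) we are reduced to finite groups, where the statement is \cite[Proposition 2.1]{BLO0}.

(b) Fix $d$ and put $N=(d+1)!$.
Let $X$ be $d$-skeletal and let $\rho\colon V\to X$ be a homomorphism.
The group $V/\ker\rho$ spans a nondegenerate simplex of $X$, so its order divides $N$.
Let $c_i(\rho)\in H^{2i}BV$ be the $i$th Chern class of the $N$-dimensional multiple of the regular representation of $V/\ker\rho$.
We claim that there are a power $q$ of $p$ and classes $\zeta_i\in H^{2iq}X$, for $1\leq i\leq N$, such that
\[
\rho^*\zeta_i=c_i(\rho)^q\quad\text{for all }\rho,
\]
and such that $H^*X$ is finitely generated over $k[\zeta]$.

For $\mathcal G$ this is Venkov's theorem \cite{Qui}.
In \eqref{eq cell}, take such classes on $X'$, $A$, and $\mathcal G$, with a common $q$.
For each $i$ we get three classes on $A$, and they agree under every homomorphism $V\to A$.
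By (a) and (N2), their differences are nilpotent.
After increasing $q$ they are equal, and we may glue them to a class $\zeta_i$ on $X''$.
Every homomorphism $V\to X''$ comes from $X'$ or $\mathcal G$, so $\zeta_i$ has the required restrictions.
The Mayer--Vietoris sequence shows that $H^*X''$ is finitely generated over $k[\zeta]$.

The assertion about $X^P$, which has finitely many components, follows from (a) and Corollary~\ref{cor noetherian}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm A}]
By Proposition~\ref{prop partial}, $\widehat X$ is noetherian, and $[BP,\widehat X]$ is the set of conjugacy classes of homomorphisms $P\to X$.
The spaces $C_{\widehat X}(f)$ are the completions of the components of $X^P$.
A homomorphism which represents a monomorphism must be injective, so the subgroups of $\widehat X$ have order at most $|X_1|$.
The equivalence of (a) and (b) now follows from Theorem~\ref{thm main}, Lemma~\ref{lem reg}, and (P1).
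If they hold, represent a Sylow subgroup of $\widehat X$ by an injective homomorphism $S\to X$.
The last assertion is then (F1).
\end{proof}

\begin{example}
It is not enough to impose the regularity condition on $X$ alone, or for elementary abelian $P$.
Let $p=2$, let $G=SL_2(3)$, and let $Q\cong Q_8$ be its Sylow $2$-subgroup.
The pushout $X=G\cup_QG$ of symmetric sets is a partial group \cite[\S5]{HL}, with forty elements.

The ring $H^*Q$ is free over a periodicity class of degree $4$, on generators of degrees $0,1,1,2,2,3$.
The subring $H^*G$ accounts for those of degrees $0$ and $3$.
By Mayer--Vietoris, $H^*X$ is free over a class of degree $4$, on generators of degrees $0,2,2,3,3,3$.
So $\reg H^*X=0$.
The only involution of $G$ is central, so each $X^V$ is a disjoint union of copies of $X$ and also has regularity zero.

On the other hand, the $G$-conjugacy class of the inclusion $Q\to G$ splits into three $Q$-conjugacy classes.
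Its component in $X^Q$ is therefore equivalent to $B\Z/2\times\Theta$, where $\Theta$ is the graph with two vertices joined by three edges.
This has regularity one.
Hence $X^\wedge_2$ is not the classifying space of any saturated fusion system.
\end{example}

\end{document}
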